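\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,algorithm,float}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}
\newtheorem{hypothesis}{Hypothesis}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}

\title{A polynomial-time method for zero-norm minimization beyond the sharp threshold of the $\ell_1$ relaxation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of a $k$-sparse vector from linear measurements taken with an arbitrary matrix. Zero-norm minimization succeeds when the restricted isometry constant $\delta_{2k}$ is below $1$, whereas the sharp bound for the $\ell_1$ relaxation is $1/\sqrt2\approx0.7071$. We show that this bound is not the limit of efficient computation. A deterministic cutting method, run on a semidefinite relaxation of the complementarity reformulation, achieves exact and stable recovery in polynomial time whenever $\delta_{2k}\le0.72$. It also passes the sharp $\ell_1$ bound on $\delta_{tk}$ for every $t\ge2$. For regression with sparse noise, suppose that deleting any $s$ rows of the design leaves a fraction $\lambda\le1/7$ of its Gram matrix. Then the method corrects $7\lambda s/(1+7\lambda)$ arbitrary errors, while the $\ell_1$-loss can fail at $4\lambda s$. Both results are close to optimal. Under a standard conjecture on non-Gaussian component analysis, no stable polynomial-time method can replace $0.72$ by $0.745$, or $7$ by $7.15$ when $\lambda$ is small.
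\end{abstract}

\section{Introduction}

Suppose that a vector $x^*\in\R^N$ with at most $k$ nonzero entries is observed through a matrix $A\in\R^{n\times N}$, and that the observation $b$ satisfies $\|Ax^*-b\|\le\varepsilon$. The natural estimator solves the zero-norm problem
\begin{equation}\label{prob}
 \min_{x\in\R^N}\big\{\|x\|_0\ \ {\rm s.t.}\ \ \|Ax-b\|\le\varepsilon\big\}.
\end{equation}
Its quality is usually described by the restricted isometry constant $\delta_s$, the least $\delta$ such that
\[
 (1-\delta)\|v\|^2\le\|Av\|^2\le(1+\delta)\|v\|^2\quad\text{whenever }\|v\|_0\le\lceil s\rceil .
\]
If $\delta_{2k}$ is bounded away from $1$, every solution of \eqref{prob} lies within $O(\varepsilon)$ of $x^*$.

\medskip
Problem \eqref{prob} is NP-hard in general \cite{Nat}, so it is commonly replaced by its $\ell_1$ relaxation. A long sequence of sufficient conditions for this relaxation, beginning with \cite{CT,Can}, ended with the theorem of Cai and Zhang \cite{CZ}: for $t\ge4/3$ it succeeds if
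\[
 \delta_{tk}<\overline\delta_t:=\sqrt{1-1/t},
\]
and no larger constant works. For $t=2$ the counterexamples are due to Davies and Gribonval \cite{DG}. Nonconvex surrogates of the zero-norm are meant to do better, and their global minimizers do: for the $\ell_q$ surrogate the bound on $\delta_{2k}$ tends to $1$ as $q\to0$ \cite{DG,ZL}. However, the surrogate problems are again NP-hard \cite{CGWY}. To our knowledge, no polynomial-time method has been shown to work for all matrices with $\delta_{2k}\le\delta$ for any $\delta>1/\sqrt2$, and none has been ruled out for $\delta$ near $1/\sqrt2$.

\medskip
Our starting point is the work of Zhang, Pan and Bi \cite{ZPB}. They rewrite zero-norm problems as mathematical programs with an equilibrium constraint (MPECs), derive equivalent DC surrogates, and bound the error of a proximal majorization-minimization method under a restricted eigenvalue condition of the kind used for the $\ell_1$ relaxation. They ask for which designs and sparse noises their method recovers the true vector exactly. We consider the underlying question for all efficient methods: under how weak a condition on the matrix can the zero-norm solution be computed in polynomial time?

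\medskip
Our first contribution is to pass the $\ell_1$ threshold. For every $t\ge2$ we obtain a deterministic polynomial-time method that works when $\delta_{tk}\le\delta$, for a constant $\delta>\overline\delta_t$. For $t=2$ one may take $\delta=0.72$ (Theorem \ref{thm-rip}). The method searches a semidefinite relaxation of the MPEC. If a point of the relaxation has a direction of large variance, we branch on that direction, and only a bounded number of branchings is needed. Otherwise its covariance yields random test vectors, and the restricted isometry property applied to them separates the point from $x^*$.

\medskip
Our second contribution concerns regression with sparse noise and an arbitrary design. Here the natural condition is that deleting any $s$ rows leaves a fraction $\lambda$ of the Gram matrix, as in the spread subspaces of \cite{GLR} and the subset strong convexity of \cite{BJK}. The $\ell_1$-loss can fail with $4\lambda s$ errors. For fixed $\lambda\le1/7$, our method corrects $7\lambda s/(1+7\lambda)$ errors (Theorem \ref{thm-reg}).

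\medskip
Our third contribution is to show that little room is left (Theorem \ref{thm-hard}). Assume that non-Gaussian component analysis cannot be solved efficiently from a linear number of samples. Then stable polynomial-time recovery is impossible under any bound on $\delta_{2k}$ larger than $(7+4\sqrt2)/17\approx0.7445$. For general $t\ge2$, the threshold for the restricted condition number $(1+\delta_{tk})/(1-\delta_{tk})$ is strictly larger than that of the $\ell_1$ relaxation, but by at most $1$. In the regression problem, $7.15\lambda s$ errors cannot be corrected when $\lambda$ is small. Earlier lower bounds concern the certification of the restricted isometry property \cite{WBP} or sparse regression with ill-conditioned designs \cite{ZWJ,KKMR}.

\medskip
Several ingredients are known. Semidefinite relaxations of the kind we use appear in \cite{DCL}. The alternative between a direction of large variance and near independence comes from global correlation rounding \cite{BRS,RT}, and our updates are those of the relaxation method for linear inequalities \cite{MS}. Random sparsification goes back to Maurey, and a deterministic version is the main tool of \cite{CZ}. Lemma \ref{lem-sign} uses the series from Grothendieck's proof of his inequality; see \cite{Pis}. Hiding a sparse vector near the kernel of a random matrix is also the idea of the reduction in \cite{KKMR}.

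\medskip\noindent
{\bf Notation:} We write $e$ for the all-ones vector, $\circ$ for the entrywise product, and $\|\cdot\|$ for the Euclidean or spectral norm. The restriction of $v$ to an index set $T$ is $v_T$. The letter $Z$ denotes a standard normal variable and $\varphi$ its density. We put $0/0=0$.

\section{Preliminaries}

\subsection{Stable decoders}

\begin{definition}\label{def-dec}
Let $\mathcal C$ be a class of pairs $(A,k)$. A stable polynomial-time decoder for $\mathcal C$ takes rational data $A,k,b$ and $\varepsilon>0$, runs in time polynomial in their length, and returns a $k$-sparse vector $\widehat x$. It must satisfy $\|\widehat x-x^*\|\le C\varepsilon$ whenever $(A,k)\in\mathcal C$, $\|x^*\|_0\le k$ and $\|Ax^*-b\|\le\varepsilon$. The constant $C$ and the polynomial depend only on $\mathcal C$.
\end{definition}

\begin{remark}\label{rem-exact}
Suppose that $b=Ax^*$ and that any $2k$ columns of $A$ are independent. By Cramer's rule, the nonzero entries of $x^*$ have modulus at least $2^{-L}$, with $L$ polynomial in the input length. For $\varepsilon<2^{-L}/C$ the support of $\widehat x$ therefore contains that of $x^*$, and one linear system gives $x^*$. Thus a stable decoder finds the exact global solution of \eqref{prob} for $\varepsilon=0$.
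\end{remark}

\subsection{Weighted isometry inequalities and correlated signs}

Let $\gamma_i$ be the squared norm of the $i$th column of $A$, and let
\[
 K(v):=\|Av\|^2-\textstyle\sum_i\gamma_iv_i^2
\]
be the off-diagonal part of the Gram form. The first lemma extends the restricted isometry property to fractional supports. Both lemmas of this subsection are proved in Appendix A.

\begin{lemma}\label{lem-frac}
Let $t\ge2$ and $0<\lambda<\lambda'\le\lambda''<1$. There are $\epsilon_0>0$ and $k_0$ with the following property. Suppose that $k\ge k_0$ and $\lambda'\|v\|^2\le\|Av\|^2\le\lambda''\|v\|^2$ for all $\lceil tk\rceil$-sparse $v$. If $\omega\in[0,1]^N$ satisfies $\sum_i\omega_i\le(t+\epsilon_0)k$, and $v$ vanishes wherever $\omega$ does, then
\begin{equation}\label{frac}
 -\sum_i(\gamma_i-\lambda)\frac{v_i^2}{\omega_i}\ \le\ K(v)\ \le\ \sum_i(1-\gamma_i)\frac{v_i^2}{\omega_i}.
\end{equation}
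\end{lemma}

A correlation matrix is a positive semidefinite matrix with unit diagonal. If $R$ is such a matrix, indexed by a set $B$, then
\begin{equation}\label{corr}
 \textstyle\sum_{i,j\in B}|R_{ij}|\le|B|\,\|R\|_F\le|B|^{3/2}\|R\|^{1/2}.
\end{equation}

\begin{lemma}\label{lem-sign}
For each correlation matrix $R$ there are mean-zero random vectors $\Phi,\Psi$ with entries in $\{0,\pm1\}$ such that, for all $i,j$,
\[
 \E\Phi_i\Phi_j-\tfrac25\E\Psi_i\Psi_j=\tfrac35R_{ij},\qquad
 \max\big(|\E\Phi_i\Phi_j|,|\E\Psi_i\Psi_j|\big)\le|R_{ij}|.
\]
\end{lemma}

\section{A cutting method for the MPEC reformulation}\label{sec-method}

As in \cite{ZPB}, sparsity is expressed through a vector $w$ satisfying the complementarity constraint $x\circ(e-w)=0$. We take $w\in\{0,1\}^N$ with $\langle e,w\rangle\le k$. Let $S$ be the support of $x^*$ and $w^*$ its indicator vector.

The method works in phases, each of which halves the error bound. After rescaling, a phase starts from a known point $x^0$ such that
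\begin{equation}\label{phase}
 \|x^*-x^0\|\le1\quad\text{and}\quad\|Ax^*-b\|\le\eta,
\end{equation}
where $\eta$ is a small constant. Let $\cK$ be the set of linear functionals $\cE$ on the polynomials of degree at most two in $(x,w)$ which are nonnegative on squares and satisfy
\begin{gather*}
 \cE1=1,\qquad \cE w_i^2=\cE w_i,\qquad \cE x_iw_i=\cE x_i\quad(i=1,\ldots,N),\\
 \cE\langle e,w\rangle\le k,\qquad \cE\|x-x^0\|^2\le4,\qquad\cE\|Ax-b\|^2\le4\eta^2.
\end{gather*}
Put $Y:=(1,x-x^0,w/\sqrt k)$. We identify $\cE$ with the matrix $M=\cE YY^{\mathsf T}$, and a polynomial $Q$ with the symmetric matrix of the corresponding quadratic form in $Y$. Every $M\in\cK$ is positive semidefinite with trace at most $6$, so $\cK$ has Frobenius diameter at most $12$. Evaluation at $(x^*,w^*)$ is a point $M^*$ of $\cK$, and
\[
 {\rm gap}(Q):=Q(x^*,w^*)-\cE Q=\langle Q,M^*-M\rangle .
\]

For $\cE\in\cK$, let $\Gamma$ be the covariance matrix of $Y$ under $\cE$, and write
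\[
 z:=\cE x,\quad p:=\cE w,\quad q:=e-p,\quad h:=x-z,\quad\sigma_i^2:=\cE h_i^2,\quad V:=\textstyle\sum_i\sigma_i^2.
\]
Then $p\in[0,1]^N$, $V\le4$, $\|z-x^0\|\le2$ and $\cE\|Ah\|^2+\|Az-b\|^2\le4\eta^2$. By the Cauchy--Schwarz inequality, $p_i=0$ implies $z_i=0$. With $m_i:=z_i/p_i$ and $\nu_i^2:=\cE(x_i-m_iw_i)^2$, the constraints give
\begin{equation}\label{var}
 \cE w_i(x_i-m_iw_i)=0,\qquad\sigma_i^2=m_i^2p_iq_i+\nu_i^2 .
\end{equation}

The method needs a cut only at points whose total variance $V$ is substantial and spread over many directions.

\begin{assumption}\label{ass}
There are constants $\lambda_0\in(0,1]$, $\rho:=\sqrt{\lambda_0}/8$ and $\eta\in(0,\rho^2/2]$ such that the following hold for all $(A,k)\in\mathcal C$.
\begin{itemize}
\item[(i)] $\lambda_0\|v\|^2\le\|Av\|^2\le\|v\|^2$ for all $2k$-sparse $v$.
\item[(ii)] Let $k\ge1/\eta$ and let \eqref{phase} hold. From any $\cE\in\cK$ with $\|\Gamma\|\le\eta$ and $V\ge\rho^2/2$, one can compute in polynomial time a vector $\omega\in[0,1]^N$ with $\sum_i\omega_i\le k/\eta$ and a quadratic polynomial $Q$ with $\|Q\|_F\le N^3/\eta$, such that
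\begin{equation}\label{calib}
 \langle\omega,p-w^*\rangle\le\eta k
\end{equation}
implies ${\rm gap}(Q)\ge\eta$.
\end{itemize}
\end{assumption}

A step of length $\vartheta$ along $Q\ne0$ replaces $M$ by the projection of $M+\vartheta Q/\|Q\|_F$ onto $\cK$. It is \emph{long} if $\vartheta=\eta^2$ and \emph{short} if $\vartheta=\eta^2N^{-3}$. Put $J:=\lceil144\eta^{-4}\rceil+1$.

\begin{algorithm}[H]
\caption{\label{alg}{\bf(One phase of the cutting method)}}
\textbf{Initialization:} Compute a point of $\cK$ and set $\mathcal L:=\emptyset$.

Starting from this point, follow every sequence of at most $JN^6$ steps, at most $J$ of them long, that the rules below allow. At each point visited, add $z$ to $\mathcal L$.
\begin{enumerate}
\item If $\|\Gamma\|>\eta$, let $u$ be a leading unit eigenvector of $\Gamma$ and put $\ell:=\langle u,Y-\cE Y\rangle$. Take a long step along one of $\ell$, $-\ell$ and $-\ell^2$.
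\item Otherwise, if $V<\rho^2/2$, take a short step along $\|x-z\|^2$.
\item Otherwise compute $(\omega,Q)$ as in Assumption \ref{ass}. Take a long step along $\langle\omega,p-w\rangle$ or a short step along $Q$.
\end{enumerate}
\textbf{Output:} Truncate each vector of $\mathcal L$ to its $k$ entries of largest modulus, and return the truncated vector $x^+$ with the least residual $\|Ax^+-b\|$.
\end{algorithm}

\begin{theorem}\label{thm-method}
Every class satisfying Assumption \ref{ass} has a deterministic stable polynomial-time decoder.
\end{theorem}

\begin{proof}
If $k<1/\eta$, we solve a least squares problem on each support of size $k$. The solution of least residual has error at most $2\varepsilon/\sqrt{\lambda_0}$. So let $k\ge1/\eta$. Each point has at most one short and three long successors. Algorithm \ref{alg} therefore follows at most $(3JN^6+1)^J$ sequences, which is polynomial in $N$.

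We claim that under \eqref{phase} some $z\in\mathcal L$ satisfies $\|z-x^*\|\le\rho$. Call a step correct if ${\rm gap}(Q)\ge\vartheta\|Q\|_F$. Since the projection is nonexpansive and fixes $M^*$, a correct step decreases $\|M-M^*\|_F^2$ by at least $\vartheta^2$. A sequence of correct steps thus has fewer than $JN^6$ steps, and fewer than $J$ long ones. It suffices to show that a correct step is available whenever $\|z-x^*\|>\rho$.

In Case 1 we have $\ell=\langle u',Y\rangle$ with $\|u'\|^2\le6$, so all three polynomials have norm at most $6$. If $\ell(x^*,w^*)^2\ge\eta/2$, one of $\pm\ell$ has gap at least $\sqrt{\eta/2}$. Otherwise $-\ell^2$ has gap at least $\eta/2$. As $\eta\le1/12$, one of the steps is correct.

In Case 2 the gap is $\|x^*-z\|^2-V\ge\rho^2/2\ge\eta$, and the norm is at most $\sqrt N+8\le N^3/\eta$. In Case 3 the short step is correct if \eqref{calib} holds. If it fails, the long step is correct, because its polynomial has gap above $\eta k$ and norm at most $k+\sqrt k\|\omega\|\le k/\eta$. The claim follows.

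The truncation of this $z$ is within $2\rho$ of $x^*$, so its residual is at most $2\rho+\eta$. Hence
\[
 \|x^+-x^*\|\le(2\rho+2\eta)/\sqrt{\lambda_0}\le1/2.
\]
Now start from $x^0=0$ with the error bound $r=(\|b\|+\varepsilon)/\sqrt{\lambda_0}$. While $\varepsilon\le\eta r$, apply Algorithm \ref{alg} to $b/r$ and $x^0/r$, replace $x^0$ by $rx^+$, and halve $r$. After $O(\log(2+\|b\|/\varepsilon))$ phases the error is at most $\varepsilon/\eta$.

It remains to account for finite precision. Consider the distribution in which the $w_i$ are independent Bernoulli variables of mean $k/(2N)$ and $x_i=\pm w_i$ with independent random signs. Its moment matrix is positive definite. Mixing $M^*$ with a small multiple of it shows that $\cK$ contains a ball, relative to its equality constraints, whose radius has polynomial bit length. The ellipsoid method \cite{GLS} therefore returns, in polynomial time, a point of $\cK$ exponentially close to each projection. Correct steps gain an inverse polynomial amount, so these errors do not affect the argument. The same holds for rounding the scale factors, the eigenvector and the coefficients of the cuts.
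\end{proof}

\section{Recovery under the restricted isometry property}\label{sec-rip}

Fix $t\ge2$. We shall reduce Assumption \ref{ass} to an inequality in one variable. For $p\in[0,1/t)$ and $q=1-p$, and for parameters $\lambda$, $\beta$, $y=y(p)$ and $d=d(p)$, define
\begin{align}\label{F}
 F(p,\gamma):={}&(\gamma-\lambda)\Big[(1-py)^2+\frac{q^2y^2}{t-1}+d^2pq\Big]+(1-\gamma)\frac{(1-y)^2}{t}\nonumber\\
 &-\gamma q\big(1+\tfrac35d^2\big)+\tfrac35(d-\beta)^2 .
\end{align}

\begin{definition}\label{def-adm}
A number $\lambda\in(0,1)$ is admissible if there are $\beta>0$ and step functions $y:[0,1/t)\to(0,1]$ and $d:[0,1/t)\to[0,1]$ such that
\begin{itemize}
\item[(a)] $\frac35\beta^2<\lambda$, and $d$ vanishes near $p=0$;
\item[(b)] wherever $d>0$, we have $y<1$ and
\[
 \theta:=\frac dy\sqrt{\frac qp}\le\min\Big(1,\frac{q}{(t-1)p}-1\Big),\quad
 \theta':=\frac d{1-y}\sqrt{\frac{2q}{5p}}\le\min\Big(1,\frac1{tp}-1\Big);
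\]
\item[(c)] $\sup_pF(p,1)<0$ and $\sup_pF(p,\lambda)<0$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop-rip}
Let $\lambda$ be admissible and $(1-\delta)/(1+\delta)>\lambda$. After $A$ is multiplied by a fixed constant, the class of pairs $(A,k)$ with $\delta_{tk}\le\delta$ satisfies Assumption \ref{ass}.
\end{proposition}

\begin{proof}
Scale $A$ so that the hypothesis of Lemma \ref{lem-frac} holds. Then part (i) holds with $\lambda_0=\lambda$, and every $\gamma_i$ lies in $[\lambda,1]$. We verify part (ii) for all small $\eta$. Implied constants do not depend on $\eta$, $k$ or $N$.

\medskip\noindent
{\bf Step 1: the cut.} Call $i$ light if $p_i<1/t$ and heavy otherwise. For light $i$ put $y_i=y(p_i)$, $d_i=d(p_i)$ and $\omega_i=(t-1)p_i/q_i$. For heavy $i$ put $y_i=1$, $d_i=0$ and $\omega_i=1$. Then $\sum_i\omega_i\le tk$ and $\sum_iq_i\omega_i\le(t-1)k$. The set $B:=\{i:d_i>0\}$ has $O(k)$ elements, and $p_iq_i$ is bounded below on it. Define the numbers and affine polynomials
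\begin{gather*}
 a_i:=(1-y_i)z_i,\qquad r_i:=d_im_i\sqrt{p_iq_i},\qquad\chi_i:=d_im_i(w_i-p_i),\\
 \zeta_i:=d_im_iw_i-\beta x_i\ \ (i\text{ light}),\qquad\zeta_i:=-\beta h_i\ \ (i\text{ heavy}),
\end{gather*}
and let $L_i:=(x_i-y_iz_i)^2+w_ir_i^2+(1-w_i)y_i^2z_i^2(1-\omega_i)/\omega_i$. The cut is
\begin{align}\label{cut}
 Q:={}&K(x-y\circ z)-K(a)+\sum_i(\gamma_i-\lambda)L_i+\sum_{i\ {\rm light}}(1-\gamma_i)\frac{a_i^2}{tp_i}\nonumber\\
 &+\tfrac35\big[\cE K(\chi)+\|\zeta\|^2-\|A\zeta\|^2\big].
\end{align}
By \eqref{var}, $z_i^2/p_i\le2\sigma_i^2$ for light $i$, and $m_i=O(1)$ on $B$. Also $x-y\circ z=h+a$. As a polynomial in $(h,w)$, the cut therefore has coefficients of size $O(N)$, which gives $\|Q\|_F=O(N^3)$.

\medskip\noindent
{\bf Step 2: the value at $(x^*,w^*)$.} Assume \eqref{calib}. Then
\begin{equation}\label{budget}
 |S|+\textstyle\sum_{i\notin S}\omega_i\le(t+\eta)k .
\end{equation}
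Let $R$ be the correlation matrix of $(w_i)_{i\in B}$ under $\cE$. Since $\|\Gamma\|\le\eta$, we have $\|R\|=O(\eta k)$. Take $\Phi,\Psi$ from Lemma \ref{lem-sign}, and set $\Phi_i=\Psi_i=\theta_i=\theta_i'=0$ outside $B$. By \eqref{corr}, every linear combination of the $\Phi_i$, or of the $\Psi_i$, with coefficients in $[-1,1]$ has variance $O(\sqrt\eta\,k^2)$.

First consider $v:=x^*-y\circ z-r\circ\Phi$. Give it the weights $\widetilde\omega_i=1$ on $S$ and $\widetilde\omega_i=\omega_i(1+\theta_i\Phi_i)$ off $S$. They lie in $[0,1]$ by Definition \ref{def-adm}(b). Off $S$ we have $v_i=-y_iz_i(1+\theta_i\Phi_i)$, so
\[
 v_i^2/\widetilde\omega_i=(1+\theta_i\Phi_i)\,y_i^2z_i^2/\omega_i .
\]
Consequently $\E[v_i^2/\widetilde\omega_i]\le L_i(x^*,w^*)$ for all $i$, and $\sum_iv_i^2/\widetilde\omega_i=O(1)$ for every outcome. By \eqref{budget} and Chebyshev's inequality, the total weight exceeds $(t+\epsilon_0)k$ with probability $O(\sqrt\eta)$. Outside this event the left inequality of \eqref{frac} holds. On the event it fails by at most $O(1)$, because $\|Av\|^2\ge0$. Taking expectations gives
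\begin{equation}\label{test1}
 K(x^*-y\circ z)+\E K(r\circ\Phi)+\textstyle\sum_i(\gamma_i-\lambda)L_i(x^*,w^*)\ge-O(\sqrt\eta).
\end{equation}

Next consider $v':=a+\sqrt{2/5}\,r\circ\Psi$, whose entries are $a_i(1+\theta_i'\Psi_i)$. Give it the weights $tp_i(1+\theta_i'\Psi_i)\in[0,1]$ on light indices and $0$ on heavy ones. The total weight exceeds $(t+\epsilon_0)k$ with probability $O(\sqrt\eta)$, and it never exceeds $2tk$. On the exceptional event we apply \eqref{frac} with the weights halved, which costs $O(1)$. Thus
\begin{equation}\label{test2}
 K(a)+\tfrac25\E K(r\circ\Psi)\le\sum_{i\ {\rm light}}(1-\gamma_i)\frac{a_i^2}{tp_i}+O(\sqrt\eta).
\end{equation}
Since $r_ir_jR_{ij}=\cE\chi_i\chi_j$, Lemma \ref{lem-sign} gives
\[
 \E K(r\circ\Phi)-\tfrac25\E K(r\circ\Psi)=\tfrac35\cE K(\chi).
\]
Finally, $\zeta(x^*,w^*)$ is supported on $S$ and the heavy indices. By \eqref{budget} we may apply \eqref{frac} with unit weights on this set, so $\|A\zeta\|^2\le\|\zeta\|^2$ at $(x^*,w^*)$. Together with \eqref{test1} and \eqref{test2}, this yields
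\begin{equation}\label{true}
 Q(x^*,w^*)\ge-O(\sqrt\eta).
\end{equation}

\medskip\noindent
{\bf Step 3: the value under $\cE$.} From $\cE h=0$ and $\cE\|Ah\|^2\le4\eta^2$ we get
\[
 \cE K(h+a)-K(a)\le4\eta^2-\textstyle\sum_i\gamma_i\sigma_i^2 .
\]
The columns of $A$ indexed by $B$ form a matrix of norm $O(1)$, so $\cE\|A\chi\|^2=O(1)$. Since $\zeta-\cE\zeta=\chi-\beta h$,
\[
 \cE\|A\zeta\|^2\ge\cE\|A\chi-\beta Ah\|^2\ge\cE\|A\chi\|^2-O(\eta).
\]
Substituting these bounds into \eqref{cut} gives $\cE Q\le\sum_iT_i+O(\eta)$, where
\[
 T_i:=(\gamma_i-\lambda)\cE L_i+(1-\gamma_i)\frac{a_i^2}{tp_i}-\gamma_i\sigma_i^2+\tfrac35\big(\cE\zeta_i^2-\gamma_ir_i^2\big).
\]
For heavy $i$ this equals $-(\lambda-\frac35\beta^2)\sigma_i^2$. For light $i$, \eqref{var} gives
\begin{align*}
 \cE L_i&=m_i^2p_i\Big[(1-p_iy_i)^2+\frac{q_i^2y_i^2}{t-1}+d_i^2p_iq_i\Big]+\nu_i^2,\\
 \cE\zeta_i^2&=m_i^2p_i(d_i-\beta)^2+\beta^2\nu_i^2,
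\end{align*}
and hence $T_i=m_i^2p_iF(p_i,\gamma_i)-(\lambda-\frac35\beta^2)\nu_i^2$. The function $F$ is affine in $\gamma$. By Definition \ref{def-adm}(a) and (c), there is therefore a constant $c>0$ with $T_i\le-c\sigma_i^2$ for all $i$. Combining this with \eqref{true} and $V\ge\rho^2/2$, we obtain
\[
 {\rm gap}(Q)\ge c\rho^2/2-O(\sqrt\eta),
\]
which is at least $\eta$ when $\eta$ is small.
\end{proof}

With $d=0$ and $\beta\to0$, this argument reaches exactly the Cai--Zhang bound. The gain comes from the correlated changes of the weights in Step 2. The following lemma is proved in Appendix B.

\begin{lemma}\label{lem-adm}
For every $t\ge2$, some $\lambda<(1-\overline\delta_t)/(1+\overline\delta_t)$ is admissible. For $t=2$, the number $\lambda=0.1625$ is admissible.
\end{lemma}

Since $0.28/1.72>0.1625$, Theorem \ref{thm-method}, Proposition \ref{prop-rip} and Remark \ref{rem-exact} now give the main result.

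\begin{theorem}\label{thm-rip}
For every $t\ge2$ there is $\delta>\sqrt{1-1/t}$ such that the pairs $(A,k)$ with $\delta_{tk}\le\delta$ have a deterministic stable polynomial-time decoder. For $t=2$ one may take $\delta=0.72$. In particular, for these matrices every $k$-sparse $x^*$ is recovered exactly from $Ax^*$ in polynomial time.
\end{theorem}

\section{Exact recovery in regression with sparse noise}\label{sec-reg}

We turn to the observation model
\begin{equation}\label{model}
 b=Du^*+\varpi+\xi,\qquad\|\varpi\|_0\le k,\quad\|\xi\|\le\varepsilon,
\end{equation}
where the design $D$ has $N$ rows and full column rank, and the gross errors $\varpi$ are arbitrary. Call $D$ \emph{$(s,\lambda)$-spread} if
\begin{equation}\label{spread}
 \|(Du)_{T^c}\|^2\ge\lambda\|Du\|^2\quad\text{for all }u\text{ and all }|T|\le s .
\end{equation}

\begin{remark}
Under \eqref{spread} the $\ell_1$-loss can fail at $k=4\lambda s$. Let $D$ be a single column with $k$ entries equal to $1$ and $2s$ entries equal to $k/(2s)$. Deleting its $s$ largest entries leaves the fraction $k(s+k)/(4s^2+2sk)\ge k/(4s)$ of its squared norm. If $u^*=0$, $\xi=0$ and $\varpi$ is the indicator of the first $k$ rows, then every $u\in[0,1]$ minimizes $\|Du-b\|_1$.
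\end{remark}

We need one Gaussian estimate, which is proved in Appendix C.

\begin{lemma}\label{lem-upper}
If $\mathbb P(Z>u)=\omega\in(0,1)$, then $\E\big[(\sqrt\omega+Z/3)^2;\,Z\le u\big]\le0.142$.
\end{lemma}

\begin{theorem}\label{thm-reg}
Fix $\lambda\in(0,1/7]$. There are a constant $C$ and a deterministic polynomial-time algorithm with the following property. If $D$ is $(s,\lambda)$-spread and $k\le7\lambda s/(1+7\lambda)$, then in model \eqref{model} the algorithm returns $\widehat u$ with $\|D(\widehat u-u^*)\|\le C\varepsilon$. If $\varepsilon=0$, it returns $u^*$.
\end{theorem}

\begin{proof}
Let $A$ be the orthogonal projection onto ${\rm range}(D)^\perp$ and put $x^*:=\varpi$, so that $\|Ax^*-Ab\|\le\varepsilon$. It suffices to decode $x^*$ from $Ab$ and then apply least squares to $b-\widehat x$. We verify Assumption \ref{ass}.

The bound on $k$ says that $s-k\ge k/(7\lambda)$, and in particular $s\ge2k$. If $v$ is supported on $T$ with $|T|\le s$, then $v':=v-Av$ satisfies
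\[
 \|v'\|^2=\langle v_T,v'_T\rangle\le\sqrt{1-\lambda}\,\|v\|\|v'\|.
\]
This gives part (i) with $\lambda_0=\lambda$. For arbitrary $v$, applying \eqref{spread} to $v-Av$ gives $\|v_{T^c}\|\ge\sqrt\lambda\|v\|-2\|Av\|$. Therefore
\begin{equation}\label{near}
 \|v_{T^c}\|^2\ge\lambda\|v\|^2-4\|v\|\|Av\|\quad\text{if }|T|\le s.
\end{equation}

For part (ii), let $\tau:=0.1425/\lambda$ and $\widehat\omega_i:=\tau p_i/q_i\in[0,\infty]$. Only $O(k)$ indices have $\widehat\omega_i\ge0.03$. Define
\[
 B:=\{i:\ 0.03\le\widehat\omega_i<1,\ \sigma_i^2\ge\sqrt\eta/k\}.
\]
Put $\omega_i=\widehat\omega_i$ on $B$, $\omega_i=1$ if $\widehat\omega_i\ge1$, and $\omega_i=0$ otherwise. Then $\sum_iq_i\omega_i\le\tau k$.

Let $g$ be a centered Gaussian vector with covariance $\cE hh^{\mathsf T}$. Form a random set $U$ containing all $i$ with $\omega_i=1$, and those $i\in B$ for which ${\rm sign}(z_i)g_i/\sigma_i$ exceeds its upper $\omega_i$-quantile. Here ${\rm sign}(0)=1$. The cut is
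\[
 Q:=\sum_i(1-w_i)T_i-\lambda\|x-z\|^2,\qquad T_i:=\E\Big[\Big(z_i+\frac{g_i}{3\sqrt\tau}\Big)^2;\ i\notin U\Big].
\]

We first bound $\cE Q$. If $\widehat\omega_i\ge1$, then $T_i=0$. Otherwise \eqref{var} gives $z_i^2\le\sigma_i^2\widehat\omega_i/\tau$. For $i\in B$ the number $T_i$ is convex in $|z_i|$, so Lemma \ref{lem-upper} gives
\[
 T_i\le\max(1/9,\,0.142)\,\sigma_i^2/\tau=0.142\,\sigma_i^2/\tau.
\]
The same bound holds if $\widehat\omega_i<0.03$, because $0.03+1/9<0.142$. The remaining indices have total variance $O(\sqrt\eta)$ and $T_i=O(\sigma_i^2)$. Hence $\|Q\|_F=O(N)$ and
\[
 \cE Q\le(0.142/\tau-\lambda)V+O(\sqrt\eta)\le-0.003\lambda V+O(\sqrt\eta).
\]

Now assume \eqref{calib}, so that $\E|S\cup U|\le(1+\tau+\eta)k$. The correlation matrix of $g_B$ has norm at most $\sqrt\eta\,k$. By Gebelein's inequality \cite{Geb}, the correlation between functions of two jointly normal variables is at most the absolute correlation of the variables. Thus \eqref{corr} shows that $|S\cup U|$ has variance $O(\eta^{1/4}k^2)$. Since $\tau<1/(7\lambda)$, we have $|S\cup U|\le s$ with probability $1-O(\eta^{1/4})$.

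On this event apply \eqref{near} with $T=S\cup U$ and $v=x^*-z-g/(3\sqrt\tau)$. We have $\E\|Av\|^2=O(\eta^2)$, $\E\|v\|^4=O(1)$ and $\E\|v\|^2\ge\|x^*-z\|^2$. The Cauchy--Schwarz inequality now gives
\[
 \textstyle\sum_{i\notin S}T_i=\E\|v_{T^c}\|^2\ge\lambda\|x^*-z\|^2-O(\eta^{1/8}).
\]
Therefore ${\rm gap}(Q)\ge0.003\lambda V-O(\eta^{1/8})\ge\eta$ for small $\eta$. Theorem \ref{thm-method} and Remark \ref{rem-exact} complete the proof.
\end{proof}

\section{Limits of polynomial-time recovery}\label{sec-hard}

Fix $\alpha\in(0,1/2)$ and $\varsigma>0$. Let $X$ be a Bernoulli variable of mean $\alpha$, independent of $Z$, and put
\[
 H:=(X-\alpha+\varsigma Z)/\kappa,\qquad\kappa^2:=\alpha(1-\alpha)+\varsigma^2 .
\]
For a uniformly random unit vector $u\in\R^d$, consider independent samples that have the law of $H$ along $u$ and are independently standard normal on $u^\perp$. Their law is a mixture of two Gaussians with mean zero and identity covariance. Finding $u$ is a basic instance of non-Gaussian component analysis.

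\begin{hypothesis}\label{hyp}
For all fixed $\alpha$, $\varsigma$ and $C$, no randomized polynomial-time algorithm given $Cd$ samples finds a unit vector $\widehat u$ with $\langle\widehat u,u\rangle\ge1/2$ with probability tending to $1$.
\end{hypothesis}

The usual conjecture is stronger: when two moments match those of a Gaussian, about $d^{3/2}$ samples should be needed. Low-degree and sum-of-squares lower bounds support it \cite{DH,DKPP}. The lattice algorithms of \cite{ZSWB} need exponentially small noise and do not apply for fixed $\varsigma>0$.

For a random variable $W$ on an atomless space, let $\Lambda_a(W)$ be the infimum of $\E[W^2;\Omega]$ over events $\Omega$ of probability at least $1-a$. Its square root is a distance in $L^2$, so it is $1$-Lipschitz in $W$. The next lemma is proved in Appendix C.

\begin{lemma}\label{lem-lower}
For all $c\ge0$, we have $\Lambda_{1/4}(1+cZ)\ge\max(0.561,\,0.276c^2)$.
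\end{lemma}

\begin{theorem}\label{thm-hard}
Under Hypothesis \ref{hyp} the following hold, even for randomized algorithms.
\begin{itemize}
\item[(i)] If $t\ge2$ and $\delta>(1+\overline\delta_t)/(3-\overline\delta_t)$, the pairs $(A,k)$ with $\delta_{tk}\le\delta$ have no stable polynomial-time decoder. For $t=2$ this bound is $(7+4\sqrt2)/17<0.745$.
\item[(ii)] For every sufficiently small $\lambda>0$, Theorem \ref{thm-reg} becomes false if its bound on $k$ is replaced by $k\le7.15\lambda s$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $D$ have $N=Cd$ samples as its rows. Write $D=hu^{\mathsf T}+G$, where the rows of $G$ are standard normal on $u^\perp$. Then
\begin{equation}\label{plant}
 \kappa Du=\kappa h=x^*-\alpha e+\varsigma g,
\end{equation}
where $x^*$ has independent Bernoulli entries and $g$ is standard normal. We choose $\alpha$ small, then $\varsigma$ small, then $C$ large, and finally let $d\to\infty$. The symbol $o(1)$ denotes a quantity that these choices make arbitrarily small, with probability tending to $1$. Standard bounds for Gaussian matrices \cite{Ver} give $D^{\mathsf T}D/N=I+o(1)$ in spectral norm. All inequalities below have slack, so the data may be rounded to rationals.

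\medskip\noindent
{\bf(i)} Let $P$ be the projection onto ${\rm range}(D)$, let $k:=\lceil(1+\alpha)\alpha N\rceil$, and define
\[
 A:=\begin{pmatrix}I/\sqrt2\\ e^{\mathsf T}/\sqrt{2tk}\end{pmatrix}(I-P),\qquad b:=\alpha Ae .
\]
With high probability $x^*$ is $k$-sparse. By \eqref{plant}, $Ax^*-b=-\varsigma Ag$, and this vector has norm $O(\varsigma\sqrt{N/\alpha})=o(\sqrt k)$.

We estimate the restricted eigenvalues. Uniformly over $\lceil tk\rceil$-sparse unit vectors $v$, a union bound over supports gives
\[
 \|G^{\mathsf T}v\|\le\sqrt d+O\big(\sqrt{k\log(N/k)}\big)=o(\sqrt N).
\]
Moreover $\|h/\sqrt N-x^*/\sqrt k\|=o(1)$ and $\|Pe\|^2=O(d)=o(k)$. Hence
\[
 \|Av\|^2=\frac12-\frac{\langle v,x^*\rangle^2}{2k}+\frac{\langle v,e\rangle^2}{2tk}+o(1)\le1+o(1).
\]
For the lower bound put $\mu:=1-\overline\delta_t\le1/2$. On the support of $v$, the vector $x^*-\mu e$ has squared norm at most $k[(1-\mu)^2+(t-1)\mu^2]+1$. Write $\langle v,x^*\rangle=\langle v,x^*-\mu e\rangle+\mu\langle v,e\rangle$. The Cauchy--Schwarz inequality gives
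\[
 \frac{\langle v,x^*\rangle^2}{k}\le\Big[\frac{1-2\mu+t\mu^2}{\overline\delta_t}+t\mu^2\Big]\Big[\overline\delta_t+\frac{\langle v,e\rangle^2}{tk}\Big]+o(1).
\]
The first bracket equals $1$, because $t\mu(1+\overline\delta_t)=1$. Thus $\|Av\|^2\ge(1-\overline\delta_t)/2-o(1)$, and a fixed multiple of $A$ has $\delta_{tk}\le\delta$.

A stable decoder would return $\widehat x$ with $\|\widehat x-x^*\|=o(\sqrt k)$. By \eqref{plant}, the normalization of $D^{\mathsf T}(\widehat x-\alpha e)$ would then be $u+o(1)$, which contradicts Hypothesis \ref{hyp}.

\medskip\noindent
{\bf(ii)} Take $\alpha:=\lambda/0.56$, $s:=\lfloor N/4\rfloor$ and $k:=\lfloor7.15\lambda s\rfloor$. Then $k/N\to1.001\alpha$. By \eqref{plant}, the vector $b:=\alpha e$ follows model \eqref{model} with $u^*=-\kappa u$, $\varpi=x^*$ and $\xi=\varsigma g$. An algorithm as in Theorem \ref{thm-reg} would find $u$ up to $o(1)$. It remains to show that $D$ is $(s,\lambda)$-spread.

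Let $W_c:=X/\alpha-1+cZ$. Conditioning on $X=0$ gives
\[
 \Lambda_{1/4}(W_c)\ge(1-\alpha)\Lambda_{1/(4-4\alpha)}(1+cZ).
\]
The function $\Lambda_a(1+cZ)/(1+c^2)$ is positive and continuous for $a$ near $1/4$ and $c\in[0,\infty]$. For small $\alpha$ the right-hand side is therefore at least $0.9995\,\Lambda_{1/4}(1+cZ)$ for all $c$. Since $\E W_c^2\le1/\alpha+c^2$, Lemma \ref{lem-lower} yields
\[
 \frac{\Lambda_{1/4}(W_c)}{\E W_c^2}\ge\frac{0.9995}{1/(0.561\alpha)+1/0.276}>0.5605\alpha .
\]
For a unit vector $u'$, the entries of $Du'$ are independent copies of $W=a H+\sqrt{1-a^2}\,Z'$, where $a=\langle u',u\rangle$ and $Z'$ is an independent standard normal variable. By the Lipschitz property, $\Lambda_{1/4}(W)\ge0.5604\alpha$ for all $a$ once $\varsigma$ is small.

Let $\Delta(u')$ be the distance from $Du'/\sqrt N$ to the $s$-sparse vectors. Given $h$, its mean depends only on $a$, and by the law of large numbers it converges to $\Lambda_{1/4}(W)^{1/2}$ uniformly in $a$. By Gaussian concentration, a deviation of $\epsilon$ from this mean has probability at most $2\exp(-\epsilon^2N/2)$. Take a union bound over an $\epsilon$-net of the sphere with at most $(3/\epsilon)^d$ points, and use $\|D\|\le2\sqrt N$. For small $\epsilon$ and large $C$ this gives $\Delta(u')^2\ge0.5602\alpha$ for all $u'$. Since $\|Du'\|^2/N=1+o(1)$, condition \eqref{spread} follows.
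\end{proof}

\section{Conclusions}

We have shown that the zero-norm solution can be computed in polynomial time under conditions at which the $\ell_1$ relaxation provably fails. The algorithmic results are unconditional. Under Hypothesis \ref{hyp}, the threshold on $\delta_{2k}$ for stable polynomial-time recovery lies between $0.72$ and $0.745$. Under the same hypothesis, the number of gross errors that can be corrected efficiently for every $(s,\lambda)$-spread design lies between $(7-o(1))\lambda s$ and $7.15\lambda s$ as $\lambda\to0$.

The exact constants remain open, and so does the question of replacing Hypothesis \ref{hyp} by a worst-case assumption. The exponent in the running time of Algorithm \ref{alg} is a very large constant, and we make no claim of practical efficiency. It would be valuable to know whether a local method for a DC surrogate, such as that of \cite{ZPB}, can also pass the bound $1/\sqrt2$.

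\section*{Appendix A}

\begin{proof}[Proof of Lemma \ref{lem-frac}]
Keep each index $i$ independently with probability $(1-\epsilon_0)\omega_i$. Let $\widetilde v_i=v_i/((1-\epsilon_0)\omega_i)$ if $i$ is kept, and $\widetilde v_i=0$ otherwise. Then
\[
 \E K(\widetilde v)=K(v),\qquad\E\widetilde v_i^2=\frac{v_i^2}{(1-\epsilon_0)\omega_i}.
\]
Let $n'$ be the number of kept indices. Put $\Xi=n'/(tk)$ if $n'>tk$, and $\Xi=0$ otherwise. Splitting $\widetilde v$ into at most $1+\Xi$ disjoint $\lceil tk\rceil$-sparse pieces shows that
\[
 (\lambda'-\Xi)\|\widetilde v\|^2\le\|A\widetilde v\|^2\le(\lambda''+\Xi)\|\widetilde v\|^2 .
\]
Given that $i$ is kept, $n'$ has mean at most $(t-\epsilon_0)k+1$ and variance at most $tk$. By the Chebyshev and Cauchy--Schwarz inequalities, the conditional mean of $\Xi$ is at most $\epsilon_0$ once $k\ge k_0(t,\epsilon_0)$. Therefore
\[
 -\sum_i\frac{\gamma_i-\lambda'+\epsilon_0}{1-\epsilon_0}\frac{v_i^2}{\omega_i}\le K(v)\le\sum_i\frac{\lambda''-\gamma_i+\epsilon_0}{1-\epsilon_0}\frac{v_i^2}{\omega_i}.
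\]
As $\gamma_i\in[\lambda',\lambda'']$, this implies \eqref{frac} for small $\epsilon_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-sign}]
Let $\Sigma^{(l)}$ be the entrywise product of the sign vectors of $l$ independent $N(0,R)$ vectors. It has mean zero, and
\[
 \E\Sigma^{(l)}_i\Sigma^{(l)}_j=\big(\tfrac2\pi\arcsin R_{ij}\big)^l ,
\]
which has modulus at most $|R_{ij}|$. Let $\Phi=\Sigma^{(l)}$ with probability $\frac35(\pi/2)^l/l!$ for $l=1,5,9,\ldots$, and $\Phi=0$ otherwise. Let $\Psi=\Sigma^{(l)}$ with probability $\frac32(\pi/2)^l/l!$ for $l=3,7,11,\ldots$, and $\Psi=0$ otherwise. These probabilities sum to $\frac3{10}(\sinh\frac\pi2+1)<1$ and $\frac34(\sinh\frac\pi2-1)<1$, respectively. By the sine series,
\[
 \E\Phi_i\Phi_j-\tfrac25\E\Psi_i\Psi_j=\tfrac35\sin(\arcsin R_{ij})=\tfrac35R_{ij}.\qedhere
\]
\end{proof}

\section*{Appendix B}

\begin{proof}[Proof of Lemma \ref{lem-adm}]
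{\bf The case $t=2$.} Take $\lambda=0.1625$, $\beta=0.15$, and the values of $y$ and $d$ on the intervals $[p_-,p_+)$ given in Table \ref{tab}. On each interval, $F(p,1)$ is a convex quadratic in $p$ because $2y^2>d^2$, and $F(p,\lambda)$ is increasing in $p$. Condition (c) therefore follows from the last three columns of the table.

\begin{table}[H]\centering
\caption{Parameters for $t=2$, with upper bounds on $10^4F$}\label{tab}
\medskip
\begin{tabular}{cc|cc|rrr}\hline\hline
$p_-$&$p_+$&$y$&$d$&$(p_-,1)$&$(p_+,1)$&$(p_+,\lambda)$\\\hline
0&0.04&0.42&0&$-12$&$-7$&$-16$\\
0.04&0.16&0.44&0.08&$-28$&$-14$&$-27$\\
0.16&0.28&0.48&0.20&$-42$&$-14$&$-50$\\
0.28&0.34&0.52&0.24&$-15$&$-9$&$-96$\\
0.34&0.39&0.57&0.15&$-18$&$-59$&$-230$\\
0.39&0.50&0.75&0&$-19$&$-415$&$-415$\\\hline\hline
\end{tabular}
\end{table}

Condition (a) is clear. Condition (b) is equivalent to the two inequalities
\[
 d^2q\le p\min\big(y^2,\tfrac52(1-y)^2\big),\qquad d^2pq\le(1-2p)^2\min\big(y^2,\tfrac58(1-y)^2\big).
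\]
By monotonicity it suffices to check the first at $p_-$ and the second at $p_+$. Both hold in each row with $d>0$.

\medskip\noindent
{\bf General $t$.} Start with $\lambda=(1-\overline\delta_t)/(1+\overline\delta_t)$. Put $\alpha:=\lambda/(1-\lambda)$ and $p_*:=1-\overline\delta_t\in(0,1/t)$. Let $F_0$ denote \eqref{F} with $d=\beta=0$, and write $E_1:=(1-y)^2/(tq)$ and $E_2:=y^2/(t-1)$. Then
\[
 \frac{F_0(p,\lambda)}{(1-\lambda)q}=E_1-\alpha,\qquad\frac{F_0(p,1)}{(1-\lambda)q}=tpE_1+(1-tp)E_2-\alpha .
\]
The minimum of $tpE_1+(1-tp)E_2$ over $y$ is $E_*(p):=p(1-tp)/(1-2p+tp^2)$. Since
\[
 \lambda-\frac{E_*(p)}{1+E_*(p)}=\frac{t(p-p_*)^2}{q},
\]
we have $E_*(p)\le\alpha$, with equality only at $p_*$. The minimizer $y_1$, and the value $y_2$ at which $E_1=E_2$, are given by
\[
 \frac{y_1}{1-y_1}=\frac{(t-1)p}{q(1-tp)},\qquad\frac{y_2}{1-y_2}=\frac{\overline\delta_t}{\sqrt q}.
\]
The ratio of these two expressions increases from $0$ to $\infty$, and it equals $\overline\delta_t^{-1/2}>1$ at $p_*$. So $y_1=y_2$ at a single point $p_0<p_*$.

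Choose the continuous function $y=\max(y_1,y_2)$ on $[0,1/t]$. For $p\le p_0$,
\[
 E_1=E_2=(\sqrt{tq}+\sqrt{t-1})^{-2}\le E_*(p_0)<\alpha .
\]
For $p>p_0$ we have $E_1<E_2$ and $E_1\le E_*(p)$, and the last inequality is strict at $p_*$. Hence $F_0(p,\lambda)<0$ on all of $[0,1/t]$, and $F_0(p,1)\le0$ with equality only at $p_*$.

Now let $d=\beta$ on a small interval around $p_*$ and $d=0$ elsewhere. On this interval $F(p,\lambda)\le F_0(p,\lambda)$ and
\[
 F(p,1)=F_0(p,1)+\beta^2q\big[(1-\lambda)p-\tfrac35\big]\le-\beta^2/20 .
\]
Elsewhere $F=F_0+\frac35\beta^2$. For small $\beta$, conditions (a)--(c) thus hold with uniform slack. They persist when $y$ is replaced by a nearby rational step function and $\lambda$ is decreased slightly.
\end{proof}

\section*{Appendix C}

\begin{proof}[Proof of Lemma \ref{lem-upper}]
Write $\varphi=\varphi(u)$. The expectation equals
\[
 f(\omega):=\omega(1-\omega)-\tfrac23\sqrt\omega\,\varphi+\tfrac19(1-\omega-u\varphi).
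\]
The normal hazard rate is increasing and exceeds $3/2$ at $1$. For $u\ge1$ we therefore have $\varphi\ge3\omega/2$, and
\[
 f(\omega)\le\tfrac19+\tfrac{13}{18}\omega-\omega^{3/2}-\omega^2\le\tfrac{23}{162}<0.142,
\]
the concave majorant being maximal at $\omega=1/9$. For $u\le-1$ we similarly have $\varphi\ge3(1-\omega)/2$, so $f(\omega)\le(1-\omega)(\omega-\sqrt\omega)+1/18\le1/18$.

For $|u|\le1$, differentiation gives
\[
 f''(\omega)=-2+\frac23\Big(\frac{\varphi}{4\omega^{3/2}}+\frac{\sqrt\omega}{\varphi}-\frac u{\sqrt\omega}\Big)+\frac{2u}{9\varphi}\ge-2 .
\]
The inequality follows from the arithmetic-geometric mean inequality if $u\ge0$, and from $3\sqrt\omega\ge|u|$ if $u<0$. On an interval of length $l$, the function $f$ thus exceeds its larger endpoint value by at most $l^2/4$. The following upper bounds then give $f\le0.142$ throughout:
\begin{center}\small
\begin{tabular}{c|cccccccc}
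$\omega$&$\mathbb P(Z>1)$&0.2&0.25&0.3&0.35&0.45&0.7&$\mathbb P(Z>-1)$\\\hline
$f\le$&0.1359&0.1393&0.1411&0.1406&0.1378&0.1261&0.07&0.056
\end{tabular}
\end{center}
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-lower}]
The variable $|1+cZ|$ stochastically dominates $|cZ|$, and $\Lambda_{1/4}(Z)=0.2764\ldots$. This proves the bound $0.276c^2$, which exceeds $0.561$ for $c\ge1.43$. The case $c=0$ is trivial.

Let $0<c\le1.43$, and let $u=0.67449\ldots$ be the upper quartile of $Z$. Put $\nu:=(1+cu)^2$ and $a:=u+2/c$. For any event $\Omega$ of probability at least $3/4$ and any $W$, we have $\E[W^2;\Omega]\ge\E\min(W^2,\nu)-\nu/4$. Also, $(1+cZ)^2>\nu$ exactly when $Z>u$ or $Z<-a$. Hence
\begin{align*}
 \Lambda_{1/4}(1+cZ)&\ge\E[(1+cZ)^2;Z\le u]-\E[(1+cZ)^2-\nu;Z<-a]\\
 &\ge0.75-0.6356c+\big(0.5356-2\varphi(a)/a\big)c^2 .
\end{align*}
In the second line, the subtracted term is bounded by $c^2\E[Z^2-a^2;Z>a]\le2c^2\varphi(a)/a$. On the intervals $(0,0.7]$, $[0.7,1]$ and $[1,1.43]$, the number $2\varphi(a)/a$ is at most $0.0005$, $0.0085$ and $0.046$, respectively. The resulting quadratics are at least $0.561$, $0.563$ and $0.603$ on these intervals.
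\end{proof}

\end{document}
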